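\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, mathtools, fullpage, microtype, hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\CAlg}{\operatorname{CAlg}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\colim}{\operatornamewithlimits{colim}}
\newcommand{\Glo}{\mathrm{Glo}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\fab}{\mathrm{fab}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CB}{\mathbf{B}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\rP}{\mathbf{P}}
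\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{definition*}{Definition}
\newtheorem*{question*}{Question}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{theorem}

\title{K\"unneth refinements and the uniqueness of equivariant TMF}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A K\"unneth refinement of an $\mathbb{E}_\infty$-ring is a global $\mathbb{E}_\infty$-ring for the family of finite groups whose fixed points are perfect and satisfy the K\"unneth formula. We prove that $\TMF$ has exactly one K\"unneth refinement without nontrivial idempotents, namely globally equivariant $\TMF$. No elliptic curve, orientation or completion theorem is assumed. Every other K\"unneth refinement of $\TMF$ is, flat locally, obtained from this one by adding the twisted sectors of a profinite group. The proof combines the unbounded denominators theorem with a general result: every K\"unneth refinement has a Hopkins--Kuhn--Ravenel character theory at every height. The latter also yields a recognition theorem for tempered cohomology.
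\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A cohomology theory has many equivariant extensions, and the useful ones are normally built from additional geometric data. For elliptic cohomology this datum is the elliptic curve. A complex periodic ring comes with a formal group, and the equivariant theory is obtained by replacing the formal group with the whole curve. This is the point of view of Ginzburg, Kapranov and Vasserot \cite{GKV95}, who conjectured that an elliptic curve determines a unique equivariant theory. Existence is now well understood. Building on \cite{Survey, Ell3, GM23}, Gepner, Linskens and Pol \cite{GLP24} construct a global $\mathbb{E}_\infty$-ring $\TMF_{\gl}$ refining topological modular forms.

In this paper we prove uniqueness for finite groups, in a form where the elliptic curve is not part of the input. The nonequivariant ring $\TMF$ already determines $\TMF_{\gl}$.

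\subsection*{K\"unneth refinements}
By a \emph{global ring} we mean a commutative algebra in global spectra for the family of finite groups \cite{Sch18, GLP24}. A global ring $R$ assigns an $\mathbb{E}_\infty$-ring $R(X)$ to every finite groupoid $X$, and $R(\CB G)$ is its ring of genuine $G$-fixed points. We single out two elementary properties of equivariant K-theory.

\begin{definition*}
A \emph{K\"unneth refinement} of an $\mathbb{E}_\infty$-ring $A$ is a global ring $R$ with $R(\mathrm{pt})\simeq A$ such that, for all finite groups $G$ and $H$,
\begin{enumerate}
\item $R(\CB G)$ is a perfect $A$-module;
\item the map $R(\CB G)\otimes_A R(\CB H)\to R(\CB G\times \CB H)$ is an equivalence.
\end{enumerate}
It is \emph{connected} if the rings $\pi_0R(\CB G)$ have no idempotents other than $0$ and $1$.
\end{definition*}

Equivariant K-theory and $\TMF_{\gl}$ are connected K\"unneth refinements. Lurie's tempered cohomology theories \cite{Ell3} are K\"unneth refinements as well.

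There is a formal way to make more examples. Call a profinite group $\Gamma$ \emph{small} if it admits only finitely many continuous homomorphisms to each finite group, and put $\CL_\Gamma X=\Map(\CB\Gamma,X)$. The components of $\CL_\Gamma\CB G$ form the set $\Rep(\Gamma,G)$ of conjugacy classes of homomorphisms. If $R$ is a K\"unneth refinement of $A$, then so is the theory of \emph{twisted sectors}
\[
\CB G\longmapsto R(\CL_\Gamma \CB G)\simeq\prod_{\rho\in\Rep(\Gamma,G)}R(\CB C_G(\rho)),
\]
see Construction~\ref{con:twisted}. This paper is concerned with the following problem.

\begin{question*}
What are all the K\"unneth refinements of a given $\mathbb{E}_\infty$-ring?
\end{question*}

\subsection*{Character theory}
We first answer the question over the algebraically closed fields of chromatic homotopy theory. There the only examples are the twisted sectors of Borel cohomology.

\begin{introthm}\label{intro:character}
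Let $R$ be a K\"unneth refinement of the Lubin--Tate theory $E$ of an algebraically closed field, of any height $n\geq 0$. After enlarging the field, there is a small profinite group $\Gamma$, unique up to isomorphism, and a natural equivalence of $E$-algebras
\[
R(X)\simeq E^{\CL_\Gamma X}.
\]
\end{introthm}

The theorem applies to any K\"unneth refinement after base change. So the shape of the character isomorphisms of Hopkins, Kuhn and Ravenel \cite{HKR00} is forced by conditions (1) and (2). It also shows that the $\rP$-divisible groups of \cite{Ell3} can be recovered from these conditions.

\begin{introthm}\label{intro:tempered}
Let $A$ be an even, weakly periodic $\mathbb{E}_\infty$-ring such that $\pi_0A$ is regular noetherian and the formal group of $A$ has finite height at every point. Let $R$ be a K\"unneth refinement of $A$. Suppose that for every map from $A$ to a Lubin--Tate theory of height zero, the group of Theorem~\ref{intro:character} is abelian and torsion-free. Then $R$ represents the tempered cohomology of a unique oriented $\rP$-divisible group over $A$.
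\end{introthm}

\subsection*{The refinements of topological modular forms}
Over $\TMF$ no such hypothesis is needed. The following is our main theorem.

\begin{introthm}\label{intro:unique}
Every connected K\"unneth refinement of $\TMF$ is equivalent to $\TMF_{\gl}$ as a global ring.
\end{introthm}

Thus, to identify a proposed model of equivariant elliptic cohomology for finite groups with $\TMF_{\gl}$, it suffices to identify its underlying ring and to check three properties. Theorem~\ref{intro:unique} is a special case of a description of all K\"unneth refinements.

\begin{introthm}\label{intro:classify}
Let $R$ be a K\"unneth refinement of $\TMF$.
\begin{enumerate}
\item There is a small profinite group $\Gamma$, unique up to isomorphism, such that the connected components of $\Spec\pi_0R(\CB G)$ are in natural bijection with $\Rep(\Gamma,G)$. Every small profinite group occurs.
\item The direct factors $R^\circ(\CB G)$ belonging to the trivial homomorphisms form a multiplicative global cohomology theory equivalent to $\TMF_{\gl}(-)$.
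\item There is a $\TMF$-algebra $C$, faithfully flat over the moduli stack of oriented elliptic curves, and a natural equivalence of $C$-algebras
\[
C\otimes_{\TMF}R(X)\simeq C\otimes_{\TMF}R^\circ(\CL_\Gamma X).
\]
\end{enumerate}
\end{introthm}

\begin{introcor}\label{intro:nogo}
No $\mathbb{E}_\infty$-ring which maps to $\mathrm{Tmf}$ has a K\"unneth refinement. In particular $\mathrm{tmf}$ and $\mathrm{Tmf}$ have none.
\end{introcor}

Let us sketch the proof. By Theorem~\ref{intro:character}, the rings $R(\CB C_{p^k})$ define finite flat group schemes over the moduli stack of elliptic curves. Over the deformation space of a supersingular curve, each is the product of the $p^k$-torsion of the curve and a constant group. The main step is to spread the first factor over the whole stack. This is an arithmetic problem, and we solve it using the unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{CDT25}. The resulting comparison on homotopy groups is lifted to $\mathbb{E}_\infty$-rings with the spectral Serre--Tate theorem.

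\begin{remark*}
We do not treat compact Lie groups of positive dimension, and we do not list the flat forms which occur in Theorem~\ref{intro:classify}(3). The equivalence of Theorem~\ref{intro:unique} covers an automorphism of $\TMF$ which acts trivially on modular forms. We do not claim that this automorphism is the identity.
\end{remark*}

\subsection*{Related work}
The closest earlier work is by Linskens, Meier and Neugebauer \cite{LMN26}. They encode global rings for abelian compact Lie groups by geometric objects built from their values on tori, and they obtain a uniqueness statement for global K-theory. Our starting point is instead the underlying ring alone. Global refinements of tempered cohomology are studied in \cite{GLP24, BDL26}.

Character isomorphisms for Lubin--Tate and tempered theories are due to \cite{HKR00, Sta13, Ell3}, and universal characters are constructed in \cite{Rag26}. In these works the loop functor is given in advance, whereas in Theorem~\ref{intro:character} it is produced from $R$. Our proof is modelled on Grothendieck's construction of the fundamental group \cite[Exp.~V]{SGA1} and uses the chromatic Nullstellensatz \cite{BSY22}. The application of unbounded denominators to fundamental groups of integral modular curves is pointed out in \cite[\S7.4.5]{CDT25}, following Ihara \cite{Iha94}; see also \cite{BC22}.

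\subsection{Conventions and notation}
\begin{enumerate}
\item Ring spectra are $\mathbb{E}_\infty$-rings, and we call them rings. An idempotent of a ring $B$ is an idempotent $e\in\pi_0B$, and $eB$ is the corresponding direct factor. The set of idempotents takes limits of rings to limits of sets.
\item The letters $G$, $H$, $K$ denote finite groups unless stated otherwise. The global orbit category $\Glo$ is the $(2,1)$-category of connected finite groupoids, and $\Glo_{\fab}$ is its full subcategory on the abelian groups. We write $\widehat H$ for the Pontryagin dual of $H$, and $B^X$ for the Borel cohomology of a groupoid $X$.
\item Lubin--Tate theories have algebraically closed residue field unless stated otherwise. At height zero this means $k[u^{\pm1}]$ with $|u|=2$ and $k$ of characteristic zero. A \emph{point} of a ring is a map from it to a Lubin--Tate theory.
\item A ring $B$ is \emph{chromatic} if $B\otimes\F_p=0$ for all $p$. For example $\TMF$ is chromatic.
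\item Homomorphisms of profinite groups are continuous. By the Yoneda lemma and compactness, natural transformations $\Rep(\Gamma,-)\to\Rep(\Gamma',-)$ correspond to conjugacy classes of homomorphisms $\Gamma'\to\Gamma$.
\end{enumerate}

\part{K\"unneth refinements}

In this part we study K\"unneth refinements of arbitrary rings. We first collect some facts about geometric fixed points. We then prove Theorem~\ref{intro:character} and apply it to even periodic rings.

\section{Recollections on global rings}\label{sec:recall}

In this section we give the basic examples and reduce questions about global rings to questions about the cohomology theories they represent. We will use the following nilpotence theorems.

\begin{theorem}\label{thm:nilpotence}
\leavevmode
\begin{enumerate}
\item \textup{\cite[Theorem D]{BSY22}} A nonzero $K(n)$-local ring has a point of height $n$.
\item \textup{\cite[\S5]{BSY22}} For $n\geq1$, a $K(n)$-local ring $B$ admits a map to the Lubin--Tate spectrum $E(P)$ of a perfect $\F_p$-algebra $P$ which detects tensor-nilpotence of maps between compact $T(n)$-local $B$-modules.
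\item \textup{\cite{MNN15}} A chromatic ring $B$ with $B\otimes\Q=0$ is zero.
\end{enumerate}
\end{theorem}

\begin{notation}
Let $R$ be a K\"unneth refinement of $A$ and let $A\to B$ be a ring map. Regarding $A$ and $B$ as global rings through the unit functor $\Sp\to\Sp_{\gl}$, we put $R_B=B\otimes_AR$. Then $R_B(X)\simeq B\otimes_AR(X)$ for every finite groupoid $X$, and $\Phi^GR_B\simeq B\otimes_A\Phi^GR$. In particular $R_B$ is a K\"unneth refinement of $B$.
\end{notation}

\begin{example}\label{ex:tmf}
Let $\CM$ be the moduli stack of elliptic curves over $\Z$, with universal curve $\bE_0$. Let $(\CM,\CO^{\mathrm{top}})$ be the moduli stack of oriented elliptic curves, with universal curve $\bE$ \cite[\S7]{Ell2}. For $U$ affine and \'etale over $\CM$ we put $A_U=\CO^{\mathrm{top}}(U)$.

Restrict the global ring of \cite[\S14]{GLP24} to finite abelian groups, and right induce it to all finite groups. We call the result $\TMF_{\gl}$. Its cohomology theory is the right Kan extension from $\Glo_{\fab}$ of $\CB H\mapsto\CO(\bE[\widehat H])$. Equivalently, it is the limit over $U$ of the tempered cohomology theories of the $\rP$-divisible groups $\bE[\rP^\infty]$ over $A_U$. On finite groupoids, tempered cohomology is perfect, commutes with base change and satisfies the K\"unneth formula \cite[\S4.7]{Ell3}. Quasi-coherent $\CO^{\mathrm{top}}$-modules are the same as $\TMF$-modules \cite{MM15}, so $\TMF_{\gl}$ is a K\"unneth refinement of $\TMF$.
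\end{example}

\begin{construction}\label{con:twisted}
Let $R$ be a global ring and let $\Gamma$ be a small profinite group. Extend $\CL_\Gamma$ to global spaces by colimits. For a $G$-space $S$ one has
\[
\CL_\Gamma(S/\!\!/G)\simeq\coprod_{\rho\in\Rep(\Gamma,G)}S^{\rho(\Gamma)}/\!\!/C_G(\rho),
\]
as one checks on orbits. The limit preserving functor $\Mod_{R_\bullet}$ of \cite[\S11.3]{GLP24} is a global $2$-ring which is genuine with respect to all finite groups. So is its composite with $\CL_\Gamma$. Indeed, base change and the projection formula are inherited because $\CL_\Gamma$ preserves pullbacks and faithful maps of finite groupoids. Representation spheres are inverted because $(S^V)^{\rho(\Gamma)}$ is a representation sphere of $C_G(\rho)$.

The main theorem of \cite{GLP24} therefore gives a global ring $R^\Gamma$ with $R^\Gamma(X)\simeq R(\CL_\Gamma X)$. Since $\CL_\Gamma$ preserves products, $R^\Gamma$ is a K\"unneth refinement whenever $R$ is.
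\end{construction}

The next lemma is a well known consequence of chromatic Tate vanishing.

\begin{lemma}\label{lem:split}
Let $R$ be a K\"unneth refinement of a $K(n)$-local ring, where $0\leq n<\infty$, and put $\varphi(H)=L_{K(n)}\Phi^HR$. Then restriction induces an equivalence of rings
\[
R(\CB G)\xrightarrow{\ \sim\ }\prod_{(H)}\varphi(H)^{hW_GH},
\]
where $(H)$ runs through the conjugacy classes of subgroups of $G$.
\end{lemma}

\begin{proof}
Write $L=L_{K(n)}$. Perfect modules over a $K(n)$-local ring are $K(n)$-local. So it suffices to show that $L(M^G)\to\prod_{(H)}(L\Phi^HM)^{hW_GH}$ is an equivalence for every $G$-spectrum $M$. Both sides are exact in $M$. By isotropy separation we may assume that $\Phi^HM=0$ unless $H$ is conjugate to a fixed subgroup $K$. Then $M^G\simeq(\Phi^KM)_{hW_GK}$ and our map is the $K(n)$-local norm map. This is an equivalence by \cite{GS96, HS96}.
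\end{proof}

\begin{notation}
We write $e^G_H$ for the idempotent of $R(\CB G)$ given by the factor $(H)$, and $e_G=e^G_G$. Thus $\varphi(G)=e_GR(\CB G)$. These idempotents are preserved by base change along maps of $K(n)$-local rings.
\end{notation}

\begin{lemma}\label{lem:idem}
Let $\alpha\colon K\to G$ be a homomorphism. The composite $R(\CB G)\to R(\CB K)\to\varphi(K)$ sends $e^G_H$ to $1$ if $\alpha(K)$ is conjugate to $H$, and to $0$ otherwise. Moreover $e_G$ restricts to zero on every proper subgroup.
\end{lemma}

\begin{proof}
Let $I=\alpha(K)$. The global structure gives a ring map from the inflation of $\res_IR$ to $\res_KR$. It induces a map $\Phi^IR\to\Phi^KR$ compatible with $R(\CB I)\to R(\CB K)$. Hence the composite factors through $R(\CB G)\to\varphi(I)$, which proves the first claim. The second follows from the first and Lemma~\ref{lem:split} for the subgroup.
\end{proof}

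We draw two consequences for chromatic rings. Both use only the case $n=0$.

\begin{proposition}\label{prop:genuine}
Let $R$ and $R'$ be K\"unneth refinements of chromatic rings. If the functors $R(-),R'(-)\colon\Glo^{\op}\to\CAlg$ are equivalent, then $R\simeq R'$ as global rings.
\end{proposition}

\begin{proof}
For a proper subgroup $H<G$ we have
\begin{equation}\label{eq:vanish}
R(\CB H)\otimes_{R(\CB G)}\Phi^GR=0,
\end{equation}
and likewise for $R'$. Indeed, after rationalization $e_G$ maps to both $0$ and $1$ in this ring, so Theorem~\ref{thm:nilpotence}(3) applies.

By \cite[\S5]{GLP24}, the hypothesis identifies the underlying naive global rings of $R$ and $R'$. Call this naive global ring $N$. Let $\lambda$ be the symmetric monoidal left adjoint of the forgetful functor to naive global spectra. The functor $\Phi^G\lambda$ preserves colimits and sends $\Sigma^\infty_+\mathcal X$ to $\Sigma^\infty_+\mathcal X(\CB G)$, so it is evaluation at $\CB G$. Under this identification, $\Phi^G$ carries the counit $\lambda N\to R$ to the usual map $R(\CB G)\to\Phi^GR$.

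We claim that both maps in $R\to R\otimes_{\lambda N}R'\leftarrow R'$ are equivalences. The fiber of $N(\CB G)\to\Phi^GR$ is a colimit of the $N(\CB G)$-modules $N(\CB H)$ with $H<G$ proper. By \eqref{eq:vanish} for $R'$, it vanishes after tensoring with $\Phi^GR'$. So the second map is an equivalence on all geometric fixed points. The first is treated in the same way.
\end{proof}

\begin{lemma}\label{lem:abelian}
Let $R$ be a K\"unneth refinement of a chromatic ring and let $\epsilon$ be an idempotent of $R(\CB G)$. Suppose that $e_K\cdot\epsilon=0$ in $R(\CB K)\otimes\Q$ for every nonabelian $K\leq G$. Then
\[
\epsilon R(\CB G)\xrightarrow{\ \sim\ }\lim_{G/H}\epsilon R(\CB H),
\]
where the limit is over the orbits with abelian isotropy.
\end{lemma}

\begin{proof}
The $G$-ring $S=\epsilon\cdot\res_GR$ has $\Phi^KS=0$ for nonabelian $K$, by Theorem~\ref{thm:nilpotence}(3). The same then holds for every $S$-module. If $\mathcal A$ is the family of abelian subgroups, it follows that $S\to F(E\mathcal A_+,S)$ is an equivalence on all geometric fixed points. Now take $G$-fixed points.
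\end{proof}

Limits of this shape compute right Kan extensions from $\Glo_{\fab}$, since every homomorphism factors through its image.

\section{The character isomorphism}\label{sec:character}

In this section we prove Theorem~\ref{intro:character}, in the following form.

\begin{theorem}\label{thm:character}
Let $R$ be a K\"unneth refinement of a Lubin--Tate theory $E$ of height $n$. There is a map $E\to E'$ of Lubin--Tate theories of height $n$, a small profinite group $\Gamma$, and a natural equivalence of $E'$-algebras
\[
\chi\colon R_{E'}(X)\xrightarrow{\ \sim\ }(E')^{\CL_\Gamma X}
\]
which sends $e_G$ to the characteristic function of the surjections $\Gamma\to G$. The group $\Gamma$ is unique up to isomorphism.
\end{theorem}

We first construct $\Gamma$ and $\chi$.

\begin{construction}\label{con:gamma}
Each $\pi_0\varphi(H)$ is a finite algebra over the complete local ring $\pi_0E$, so it has finitely many primitive idempotents. Choose a sequence $(H_i,\gamma_i)_{i\geq1}$ which lists, up to isomorphism, all pairs of a finite group $H$ and a primitive idempotent $\gamma$ of $\varphi(H)$.

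We define pairs $(G_i,\delta_i)$ of the same kind, starting from the trivial group $G_0$ and $\delta_0=1$. A tensor product of nonzero perfect $E$-modules is nonzero. So by the K\"unneth formula, $\delta_{i-1}\otimes\gamma_i$ is a nonzero idempotent of $R(\CB(G_{i-1}\times H_i))$. By Lemma~\ref{lem:split} its image in $\varphi(G_i)$ is nonzero for some subgroup $G_i\leq G_{i-1}\times H_i$. Let $\delta_i$ be a primitive idempotent below this image. Both projections $G_i\to G_{i-1}$ and $G_i\to H_i$ are surjective by Lemma~\ref{lem:idem}. Put $\Gamma=\lim G_i$.

The rings $\delta_iR(\CB G_i)$ form a direct system. Each is a nonzero perfect $E$-module, so its unit is nonzero in $K(n)$-homology. The same then holds for the colimit. By Theorem~\ref{thm:nilpotence}(1) the colimit maps to a Lubin--Tate theory $E'$ of height $n$. The map $\pi_0E\to\pi_0E'$ is flat and local, and the residue field of $\pi_0E$ is algebraically closed. So primitive idempotents remain primitive over $E'$, and we may replace $E$ by $E'$.

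We now have compatible $E$-algebra maps $x_i\colon R(\CB G_i)\to E$ with $x_i(\delta_i)=1$. By the Yoneda lemma they define natural maps $R(X)\to E^{\Map(\CB G_i,X)}$. In the limit we obtain
\[
\chi\colon R(X)\to E^{\CL_\Gamma X},\qquad\text{where }\CL_\Gamma X=\colim_i\Map(\CB G_i,X).
\]
\end{construction}

For $\rho\colon\Gamma\to G$ let $x_\rho\colon R(\CB G)\to E$ be the value of $\chi$ at $\rho$. Since $x_i$ factors through $\varphi(G_i)$, Lemma~\ref{lem:idem} gives
\begin{equation}\label{eq:image}
x_\rho(e^G_H)=1\quad\Longleftrightarrow\quad\rho(\Gamma)\text{ is conjugate to }H.
\end{equation}
The main step is to apply the K\"unneth formula to the diagonal subgroup.

\begin{lemma}\label{lem:diagonal}
Let $\rho\colon\Gamma\to H$ be surjective and let $Z$ be the center of $H$. The component of $\chi$ at $\rho$ is an equivalence $d_\rho R(\CB H)\simeq E^{\CB Z}$ for a primitive idempotent $d_\rho$ of $\varphi(H)$. For any $\rho'\colon\Gamma\to H$ we have $x_{\rho'}(d_\rho)=1$ if and only if $\rho'$ is conjugate to $\rho$.
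\end{lemma}

\begin{proof}
The normalizer of the diagonal $\Delta\leq H\times H$ is the image of the injection $H\times Z\to H\times H$, $(h,z)\mapsto(h,hz)$. So the Weyl group of $\Delta$ is $Z$, and it is a direct factor of the normalizer. The factor $(\Delta)$ in Lemma~\ref{lem:split} is therefore a map
\[
R(\CB H)\otimes_ER(\CB H)\to\varphi(H)^{\CB Z}
\]
which inverts the idempotent $e_\Delta^{H\times H}$. On the first tensor factor it is the projection to $\varphi(H)$, followed by the inclusion of constants. On the second it is induced by the identity component $\CB Z\subset\Map(\CB H,\CB H)$.

Now base change along $x_\rho$ in the first factor. By \eqref{eq:image}, $x_\rho$ factors through $\varphi(H)$. Since $\varphi(H)$ is perfect, $\varphi(H)^{\CB Z}\simeq\varphi(H)\otimes_EE^{\CB Z}$. We obtain a map $R(\CB H)\to E^{\CB Z}$ which is the localization at the idempotent
\[
d_\rho=(x_\rho\otimes\mathrm{id})(e^{H\times H}_\Delta).
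\]
This map is the component of $\chi$ at $\rho$, because restriction along $\rho$ identifies $\CB Z$ with the component of $\rho$ in $\CL_\Gamma\CB H$. As $E^{\CB Z}$ has no nontrivial idempotents, $d_\rho$ is primitive. It lies below $e_H$ by \eqref{eq:image}.

Finally $x_{\rho'}(d_\rho)=x_{(\rho,\rho')}(e^{H\times H}_\Delta)$. By \eqref{eq:image} this equals $1$ exactly when the image of $(\rho,\rho')$ is conjugate to $\Delta$, that is, when $\rho'$ is conjugate to $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:character}]
Let $\mathcal S(H)\subset\CL_\Gamma\CB H$ be the groupoid of surjections. By Lemma~\ref{lem:diagonal}, $\rho\mapsto d_\rho$ is an injection from $\pi_0\mathcal S(H)$ to the set of primitive idempotents of $\varphi(H)$. In particular $\Gamma$ is small. This map is also surjective. Indeed, the composite $\rho\colon\Gamma\to G_i\to H_i$ satisfies $x_\rho(\gamma_i)=1$, so $\gamma_i=d_\rho$. We conclude that $\chi$ restricts to an equivalence $\varphi(H)\simeq E^{\mathcal S(H)}$.

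Sorting homomorphisms by their image gives $\CL_\Gamma\CB G\simeq\coprod_{(H)}\mathcal S(H)_{hW_GH}$. By Lemma~\ref{lem:split} and naturality, $\chi$ at $\CB G$ is thus the product of the equivalences
\[
\varphi(H)^{hW_GH}\simeq\bigl(E^{\mathcal S(H)}\bigr)^{hW_GH}.
\]
The claim about $e_G$ is \eqref{eq:image}. Uniqueness holds because $\Rep(\Gamma,G)$ is the set of primitive idempotents of $R(\CB G)$.
\end{proof}

\begin{definition}
Let $R$ be a K\"unneth refinement of $A$ and let $x\colon A\to E$ be a point. We write $\Gamma_x$ for the group attached to $R_E$. We call $x$ \emph{split} if $\chi$ is defined over $E$ itself, and we then fix a choice of $\chi$. Every point becomes split after enlarging the residue field.
\end{definition}

\begin{corollary}\label{cor:hkr}
Let $x\colon A\to E$ be a split point of height $n\geq1$, and let $\widehat\bG$ be the $p$-divisible group of the formal group of $E$.
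\begin{enumerate}
\item For abelian $H$, the $E$-module $R_E(\CB H)$ is free on finitely many even generators, and $\Spec\pi_0R_E(\CB H)\cong\widehat\bG[\widehat H]\times\Hom(\Gamma_x,H)$ naturally in $H$.
\item The connected components of $\Spec\pi_0R_E(\CB G)$ form the set $\Rep(\Gamma_x,G)$.
\item Its fiber over a geometric point of $\Spec\pi_0E[1/p]$ is naturally $\Rep(\Lambda_x\times\Gamma_x,G)$, where $\Lambda_x\cong\Z_p^n$. A point of the fiber lies on the component given by its restriction to $\Gamma_x$.
\end{enumerate}
\end{corollary}

\begin{proof}
For abelian $H$ we have $\CL_\Gamma\CB H\simeq\CB H\times\Hom(\Gamma,H)$. Now combine Theorem~\ref{thm:character} with the computation of $E^*(\CB H)$ and the character isomorphism of \cite[\S5 and Theorem C]{HKR00}.
\end{proof}

\section{Refinements of even periodic rings}\label{sec:even}

In this section we pass from points to even periodic rings and prove Theorem~\ref{intro:tempered}.

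\begin{definition}
A ring $A$ is \emph{regular} if it is even and weakly periodic, $\pi_0A$ is regular noetherian, and its formal group has finite height at every point.
\end{definition}

A regular ring is chromatic. Indeed, the ideal $(p,v_1,v_2,\dots)$ is the unit ideal over $A$ and is zero over $A\otimes\F_p$. If $\pi_0A$ is complete local, with height $n$ at the closed point, then $A$ is $K(n)$-local.

\begin{lemma}\label{lem:local}
Let $A$ be regular, with $\pi_0A$ complete local of height $n$ at the closed point.
\begin{enumerate}
\item There is a point $A\to E$ of height $n$ which is a local homomorphism on $\pi_0$.
\item Let $A\to E$ be such a point and let $M$ be a perfect $A$-module. If $E\otimes_AM$ is free on $c$ even generators, then so is $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_d$ be a regular system of parameters and put $\kappa=A/(t_1,\dots,t_d)$.

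(1) If $n=0$ then $\kappa=A\otimes_{\Q[t_1,\dots,t_d]}\Q$ is a ring, and we take any point of it. Otherwise let $V$ be a finite spectrum of type $n$. Then $\kappa\otimes V$ is a nonzero compact $T(n)$-local $A$-module, and its identity is not tensor-nilpotent. For $A\to E(P)$ as in Theorem~\ref{thm:nilpotence}(2) we get $\kappa\otimes_AE(P)\neq0$. So the $t_i$ generate a proper ideal of $\pi_0E(P)$. By completeness they generate a proper ideal of $P$. A map from $P$ to an algebraically closed field which kills this ideal gives the required point.

(2) The module $\kappa$ admits a unital multiplication and its homotopy is a graded field. So $\kappa\otimes_AM\simeq\kappa^a\oplus\Sigma\kappa^b$ for some $a$ and $b$. Let $\kappa'$ be the analogous quotient of $E$. Since the point is local, $\pi_*(\kappa\otimes_A\kappa')$ is nonzero and finite dimensional over $\pi_*\kappa'$. Computing the dimension of $\pi_*(\kappa\otimes_A\kappa'\otimes_AM)$ in two ways gives $a+b=c$.

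As $\pi_*M$ has a finite free resolution, $M$ has a finite cell structure. Both $a-b$ and $c$ equal the number of even cells minus the number of odd cells. Hence $b=0$. By Nakayama's lemma and descending induction on $i$, the modules $M/(t_1,\dots,t_i)$ are all even. So the $t_i$ form a regular sequence on $\pi_0M$, which is therefore free of rank $c$.
\end{proof}

\begin{lemma}\label{lem:components}
Let $A\to E$ be as in Lemma~\ref{lem:local}, and assume that the residue field of $\pi_0A$ is algebraically closed. Let $R$ be a K\"unneth refinement of $A$ for which this point is split. Then $R(\CB G)\to R_E(\CB G)$ is a bijection on idempotents.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:split}, an idempotent on either side is a family of $W_GH$-invariant idempotents of the rings $\varphi(H)$. So it suffices to treat $\varphi(H)\to E\otimes_A\varphi(H)$. The target is a product of copies of $E^{\CB Z(H)}$, hence free on even generators. By Lemma~\ref{lem:local} so is the source. On $\pi_0$ we thus have the base change of a finite algebra along a local map of strictly henselian rings, and this preserves idempotents.
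\end{proof}

\begin{proposition}\label{prop:flat}
Let $R$ be a K\"unneth refinement of a regular ring $A$, and put $Y_G=\Spec\pi_0R(\CB G)$.
\begin{enumerate}
\item For abelian $H$, the ring $R(\CB H)$ is finite flat over $A$. The assignment $H\mapsto Y_H$ is an additive functor to finite flat commutative group schemes over $\pi_0A$.
\item For every $G$, the ring $R(\CB G)[1/|G|]$ is finite \'etale over $A[1/|G|]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Flatness and \'etaleness can be checked after completing $A$ at a maximal ideal. Choose a split point $A\to E$ as in Lemma~\ref{lem:local}. By Theorem~\ref{thm:character}, $R_E(\CB H)$ is free on even generators. If $|G|$ is invertible, then $R_E(\CB G)$ is a finite product of copies of $E$. Lemma~\ref{lem:local} gives flatness in both cases, and in the second case the closed fiber is \'etale. By flatness and the K\"unneth formula, $H\mapsto Y_H$ preserves finite products, which gives the group structure.
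\end{proof}

Recall from \cite[Theorem 3.5.5]{Ell3} that a preoriented $\rP$-divisible group over $A$ is the same as a functor $\Glo_{\fab}^{\op}\to\CAlg_A$ with the following properties. Its values are finite flat, it satisfies the K\"unneth formula, and the associated group schemes $Y_H$ take short exact sequences to short exact sequences for the flat topology. Tempered cohomology is the right Kan extension of this functor.

\begin{proof}[Proof of Theorem~\ref{intro:tempered}]
Let $x\colon A\to E$ be a split point of positive height. Its composite with a point of $E$ of height zero has group $\Lambda_x\times\Gamma_x$, by Corollary~\ref{cor:hkr}(3). So $\Gamma_x$ is abelian and torsion-free for every point $x$, and $\Hom(\Gamma_x,-)$ is exact on finite abelian groups. By Corollary~\ref{cor:hkr}(1) and Lemma~\ref{lem:local}(1), the functor $H\mapsto Y_H$ is exact on every closed fiber. It is then exact by the fiberwise criterion for flatness. Thus the restriction of $R(-)$ to $\Glo_{\fab}$ is a preoriented $\rP$-divisible group $\bG$, and no other choice of $\bG$ is possible.

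Being oriented means that for each $p$ the Bott map is an isomorphism. This is a map of line bundles over $\pi_0A^\wedge_p$, so it can be tested at split points $A\to E$ lying over the closed points of characteristic $p$. There the identity component of $\bG$ is given by the functor $\CB H\mapsto E^{\CB H}$. This is the Quillen $p$-divisible group with its tautological orientation \cite[\S2.4]{Ell3}. So $\bG$ is oriented.

Finally, suppose that $e_K\neq0$ in $R(\CB K)\otimes\Q$. The corresponding factor has a point of height zero, which restricts to a point $x$ of $A$. Then $K$ is a quotient of $\Gamma_x$, so it is abelian. By Lemma~\ref{lem:abelian} with $\epsilon=1$, the functor $R(-)$ is right Kan extended from $\Glo_{\fab}$.
\end{proof}

\part{Topological modular forms}

We now specialize to $\TMF$. We begin with the arithmetic input, which involves no homotopy theory. We then decompose a K\"unneth refinement into sectors, identify the untwisted sector, and deduce the main theorems.

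\section{Finite flat group schemes on the moduli stack}\label{sec:arith}

In this section we show that a copy of $\bE_0[p^k]$ which splits off near one supersingular curve extends over all of $\CM$.

A \emph{supersingular disc} at $p$ is a map $\Spec\CO\to\CM$, where $\CO\cong W(k)[\![u]\!]$ is the universal deformation ring of a supersingular curve over an algebraically closed field $k$ of characteristic $p$. It is a regular morphism. Let $\CM(N)$ be the stack of elliptic curves with a Drinfeld basis of level $N$. We use the following facts from \cite[Chapter 5]{KM85}. The stack $\CM(N)$ is regular and finite flat over $\CM$, and it is a $\GL_2(\Z/N)$-torsor over $\CM[1/N]$. If $N$ is a power of $p$, its pullback to a supersingular disc at $p$ is the spectrum of a regular local ring $\CO_N$. We regard $\CM(N)$ as a stack over $\Z[\zeta_N]$ by the Weil pairing.

\begin{lemma}\label{lem:purity}
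Let $N\geq1$ be a power of $p$. Let $Z$ be a finite \'etale cover of $\CM(N)_\Q$ which splits over $\CO_N[1/p]$. Then the normalization of $\CM(N)$ in $Z$ is \'etale over $\CM(N)_{\Z_{(p)}}$.
\end{lemma}

\begin{proof}
Normalization commutes with regular base change. So the normalization is \'etale over a neighborhood of the image of the closed point of $\Spec\CO_N$. Every irreducible component of $\CM(N)_{\F_p}$ surjects onto the irreducible stack $\CM_{\F_p}$, and therefore contains this point. Hence there is no ramification in codimension one, and we conclude by Zariski--Nagata purity.
\end{proof}

The unbounded denominators theorem \cite[Theorem 1.0.1 and Remark 6.3.1]{CDT25} says the following. Let $f$ be a modular function for a finite index subgroup of $\SL_2(\Z)$, holomorphic on the upper half plane $\mathbb H$ and meromorphic at the cusps. If its Fourier coefficients lie in the ring of integers of a number field, then $f$ is invariant under a congruence subgroup. The next lemma is a variant of \cite[\S7.4.5]{CDT25}.

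\begin{lemma}\label{lem:cdt}
Let $N\geq3$ and let $Z\to\CM(N)$ be finite \'etale. There is a finite extension $L/\Q(\zeta_N)$, unramified at all finite places, such that $Z$ splits over $\CM(N)\otimes_{\Z[\zeta_N]}L$.
\end{lemma}

\begin{proof}
Put $t=q^{1/N}$. The level structures on the Tate curve give finitely many maps $\Spec\Z[\zeta_N](\!(t)\!)\to\CM(N)$ over $\Z[\zeta_N]$, which reach all the cusps. Pull $Z$ back along one of them. The result is tamely ramified along $t=0$, since the generic point of this divisor has characteristic zero. By Abhyankar's lemma \cite[XIII.5]{SGA1}, the ramification indices are prime to the residue characteristic of every closed point of the divisor. So they equal $1$. By purity the cover extends over $\Z[\zeta_N][\![t]\!]$, and hence it comes from $\Z[\zeta_N]$. We can thus choose an unramified extension $L/\Q(\zeta_N)$ such that all these pullbacks split over $\CO_L(\!(t)\!)$.

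Over $\mathbb C$, the cover $Z$ gives a cover of $\Gamma(N)\backslash\mathbb H$. Let $\Gamma'\backslash\mathbb H$ be one of its components. It is unramified at the cusps, so $\Gamma'$ contains all $\SL_2(\Z)$-conjugates of $\left(\begin{smallmatrix}1&N\\0&1\end{smallmatrix}\right)$.

A global function on $Z$ restricts to a modular function for $\Gamma'$ with expansion in $\CO_L(\!(t)\!)$. It is therefore invariant under a congruence subgroup. As $Z_\Q$ is an affine curve, finitely many of these functions generate the coordinate ring of $\Gamma'\backslash\mathbb H$. Hence $\Gamma'$ contains $\Gamma(MN)$ for some $M$. But $\Gamma(MN)$ and the above conjugates generate $\Gamma(N)$ \cite{Woh64}. So $\Gamma'=\Gamma(N)$.

It follows that over $L$ the cover $Z$ is pulled back from a finite \'etale $L$-scheme. This scheme splits over $L(\!(t)\!)$, and so it is split.
\end{proof}

\begin{corollary}\label{cor:simply}
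Let $Z$ be a finite \'etale cover of $\CM_\Q$. If for every $p$ it splits over the generic fiber of some supersingular disc at $p$, then it is split.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:purity} with $N=1$, it extends to a finite \'etale cover of $\CM$. It is well known that $\CM$ is simply connected, and we can see this as follows. By Lemma~\ref{lem:cdt} the geometric monodromy is trivial on $\Gamma(3)$ and $\Gamma(4)$, which generate $\SL_2(\Z)$. So $Z$ comes from a finite \'etale $\Q$-scheme. This is unramified at all primes, as $\CM\to\Spec\Z$ is smooth and surjective. It is split by Minkowski's theorem.
\end{proof}

\begin{theorem}\label{thm:spread}
Let $m>1$ be a power of $p$, and let $Y$ be a finite flat commutative group scheme over $\CM$ which is killed by $m$. Suppose given an isomorphism $Y_\CO\cong\bE_0[m]_\CO\times D$ over a supersingular disc at $p$, with $D$ constant. Then the inclusion of the first factor extends uniquely to a homomorphism $\iota\colon\bE_0[m]\to Y$ over $\CM$, and $\iota$ is an open and closed immersion.
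\end{theorem}

\begin{proof}
Let $\Omega$ be an algebraic closure of the fraction field of $\CO$, which we use as a base point. Put $V=\bE_0[m](\Omega)$, so that $Y(\Omega)=V\oplus D$. Let $\iota\colon V\to Y(\Omega)$ be the inclusion. Let $F$ be the field of algebraic numbers in $W(k)[1/p]$. Then $\Gal(\overline\Q/F)$ is an inertia group at $p$.

Put $N=pm$. The scheme $Y$ is \'etale over $\CM[1/p]$ and splits over $\CO_N[1/p]$. By Lemmas~\ref{lem:purity} and~\ref{lem:cdt}, it splits over $\CM(N)\otimes_{\Z[\zeta_N]}L$ with $L$ unramified over $\Q(\zeta_N)$. Such a field is contained in $F(\zeta_N)=F\otimes\Q(\zeta_N)$. Hence $Y$ splits over $\CM(N)_F$. This means that $\pi_1(\CM_F)$ acts on $Y(\Omega)$ through $\GL_2(\Z/N)$, as it does on $V$. Since $\CO_N$ is a domain, $\pi_1(\CO[1/p])$ surjects onto $\GL_2(\Z/N)$. Therefore $Y(\Omega)=V\oplus D$ is a decomposition of $\pi_1(\CM_F)$-modules, with trivial action on $D$.

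As an $\SL_2(\Z)$-module, $V\cong(\Z/m)^2$ has only scalar endomorphisms and has no coinvariants. So the homomorphisms $V\to Y(\Omega)$ which commute with the geometric monodromy form the group $\Z/m\cdot\iota$. The Galois group of $\Q$ acts on this group by a character. The character is unramified away from $p$, since both group schemes are \'etale over $\CM[1/p]$. It is unramified at $p$ by the previous paragraph. So it is trivial, and $\iota$ is an open and closed immersion defined over $\CM[1/p]$.

To extend it over $p$ we use the following observation. A section of a vector bundle on $\CM$ is determined by its restriction to $\CO$. Moreover, a section $f$ over $\CM[1/p]$ whose restriction to $\CO[1/p]$ is integral extends over $\CM$. Otherwise let $a>0$ be minimal such that $p^af$ extends. Then $p^af$ is nonzero on the integral stack $\CM_{\F_p}$, hence nonzero over $\CO/p$, a contradiction.

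Apply this to the map $\iota^*\colon\CO_Y\to\CO_{\bE_0[m]}$, to the idempotent $\epsilon$ of $\CO_Y$ which cuts out the image of $\iota$, and to the inverse of $\iota^*$ on $\epsilon\CO_Y$. All three are integral over $\CO$. So they extend over $\CM$, and the identities between them continue to hold.
\end{proof}

\section{The decomposition into sectors}\label{sec:sectors}

From now on $R$ is a K\"unneth refinement of $\TMF$. In this section we construct the group $\Gamma$ of Theorem~\ref{intro:classify}.

\begin{notation}\label{not:points}
The rings $A_U$ of Example~\ref{ex:tmf} are regular, and we write $R_U$ for $R_{A_U}$. Since $R(X)$ is perfect, it is the limit of the $R_U(X)$. The schemes $\Spec\pi_0R_U(\CB G)$ glue to a finite morphism $Y_G\to\CM$. Idempotents of $R(\CB G)$ correspond to open and closed subsets of $Y_G$.

For each closed point $s$ of $\CM$, let $A_s$ be the completed strict henselization of $\CO^{\mathrm{top}}$ at $s$. Choose a split point $A_s\to E_s$ as in Lemma~\ref{lem:local}, and write $\Gamma_s$ and $\Lambda_s$ for its groups. For every prime $p$ we also fix one supersingular point $s_p$ of characteristic $p$. Then $A_{s_p}\to E_{s_p}$ is a map of Lubin--Tate theories of height two, so $\Spec\pi_0E_{s_p}\to\CM$ is a supersingular disc.
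\end{notation}

\begin{proposition}\label{prop:iota}
There are open and closed immersions $\iota_H\colon\bE_0[\widehat H]\to Y_H$ of group schemes over $\CM$, natural in the abelian group $H$. For a $p$-group $H$, the restriction of $\iota_H$ to $\pi_0E_{s_p}$ is the composite
\[
\bE_0[\widehat H]\cong\Spec E_{s_p}^0(\CB H)\subset Y_H
\]
of the isomorphism given by the orientation and the inclusion of Corollary~\textup{\ref{cor:hkr}(1)}.
\end{proposition}

\begin{proof}
For cyclic $p$-groups, combine Proposition~\ref{prop:flat}, Corollary~\ref{cor:hkr}(1) and Theorem~\ref{thm:spread}. Both sides are additive, so this defines $\iota_H$ for all $H$. Naturality for $p$-groups can be checked over the disc, where it is clear. The general case follows by primary decomposition.
\end{proof}

\begin{construction}
By Proposition~\ref{prop:flat}, the $Y_G$ are finite \'etale over $\CM_\Q$. Fix a geometric point $\xi$ of $\CM_\Q$. For each $s$, fix an \'etale path from $\xi$ to a geometric point of $\Spec\pi_0E_s\otimes\Q$. Corollary~\ref{cor:hkr}(3) then gives a profinite group $\Pi$, a natural bijection $Y_G(\xi)\cong\Rep(\Pi,G)$, and for each $s$ a decomposition
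\[
\Pi=\Lambda_s\times\Gamma_s.
\]
We have $\bE_0[\widehat H](\xi)=\Hom(\Lambda,H)$, where $\Lambda\cong\widehat\Z^2$ is the Pontryagin dual of the torsion of $\bE_0(\xi)$. So the maps $\iota_H$ are induced by a surjection $\Pi\to\Lambda$. We define $\Gamma$ to be its kernel.
\end{construction}

\begin{lemma}\label{lem:product}
We have $\Gamma\subset\Gamma_s$ for all $s$. Moreover $\Pi\cong\Lambda\times\Gamma$ in such a way that $\Gamma_{s_p}=\Lambda^{(p)}\times\Gamma$, where $\Lambda^{(p)}$ is the prime-to-$p$ part of $\Lambda$. In particular $\Gamma$ is small.
\end{lemma}

\begin{proof}
Let $H$ be abelian. The homomorphisms $\Pi\to H$ which are trivial on $\Gamma_s$ are the points on the identity component of $Y_H$ over $\pi_0E_s$. The image of $\iota_H$ is open and closed and contains the identity section, so it contains this component. Hence these homomorphisms are trivial on $\Gamma$. As $\Pi/\Gamma_s$ is abelian, we get $\Gamma\subset\Gamma_s$.

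If $s=s_p$ and $H$ is a $p$-group, the image of $\iota_H$ equals the identity component. So $\Gamma_{s_p}$ is the preimage of $\Lambda^{(p)}$, and the central subgroup $\Lambda_{s_p}\subset\Pi$ maps isomorphically to the $p$-part of $\Lambda$. Together these subgroups give a central section of $\Pi\to\Lambda$.
\end{proof}

\begin{proposition}\label{prop:sectors}
The connected components of $Y_G$ are in natural bijection with $\Rep(\Gamma,G)$. A point of $Y_G(\xi)=\Rep(\Pi,G)$ lies on the component given by its restriction to $\Gamma$.
\end{proposition}

\begin{proof}
An element of $\pi_1(\CM_\Q,\xi)$ acts on $\Rep(\Pi,-)$ through an automorphism of $\Pi$. This automorphism preserves $\Gamma$, because the $\iota_H$ are defined over $\CM$. The restriction $\Rep(\Pi,G)\to\Rep(\Gamma,G)$ is surjective by Lemma~\ref{lem:product}. So $\Rep(\Gamma,G)$ is the fiber of a finite \'etale quotient of $(Y_G)_\Q$. The monodromy over the disc at $s_p$ preserves the restriction to $\Gamma_{s_p}$, by Corollary~\ref{cor:hkr}(3), and so it preserves the restriction to $\Gamma$. By Corollary~\ref{cor:simply} the quotient is constant. This divides $(Y_G)_\Q$ into open and closed pieces indexed by $\rho\in\Rep(\Gamma,G)$. Let $Y_\rho$ be their closures in $Y_G$.

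Pull back along the flat map $\Spec\pi_0A_s\to\CM$, which commutes with taking these closures. By Lemma~\ref{lem:components}, $Y_G$ becomes a disjoint union of local schemes indexed by $\sigma\in\Rep(\Gamma_s,G)$. Rationally each of them is finite \'etale over a connected base, and its fiber consists of the extensions of $\sigma$ to $\Pi$. Therefore its closed point lies in $Y_\rho$ if and only if $\rho=\sigma|_\Gamma$. So every closed point of $Y_G$ lies in exactly one $Y_\rho$, and $Y_G=\coprod_\rho Y_\rho$.

It remains to see that $Y_\rho$ is connected. A locally constant function $c$ on $Y_G$ is determined by its values on $Y_G(\xi)$. Write a homomorphism out of $\Lambda\times\Gamma$ as a pair $(\lambda,\rho)$. By Corollary~\ref{cor:hkr} at $s_p$, the value $c(\lambda,\rho)$ does not change if we replace the $p$-part of $\lambda$ by the trivial homomorphism. Doing this for all $p$ dividing $|G|$ gives $c(\lambda,\rho)=c(1,\rho)$.
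\end{proof}

\begin{notation}
We write $\epsilon_\rho$ for the idempotent of $R(\CB G)$ given by $Y_\rho$. The \emph{untwisted sector} is $R^\circ(\CB G)=\epsilon_1R(\CB G)$. Trivial homomorphisms are preserved by composition, so $R^\circ$ is a functor $\Glo^{\op}\to\CAlg$ under $R(-)$. We extend it to finite groupoids by taking products over components. By the proof above,
\begin{equation}\label{eq:untwisted}
E_s\otimes_{\TMF}R^\circ(X)\simeq E_s^{\CL_{\Gamma_s/\Gamma}X}.
\end{equation}
\end{notation}

\section{The untwisted sector}\label{sec:untwisted}

In this section we prove the following.

\begin{theorem}\label{thm:untwisted}
The functors $\TMF_{\gl}(-)$ and $R^\circ$ from $\Glo^{\op}$ to $\CAlg$ are equivalent.
\end{theorem}

Consider the two diagrams of rings
\[
T(U,H)=A_U\otimes_{\TMF}\TMF_{\gl}(\CB H),\qquad T'(U,H)=A_U\otimes_{\TMF}R^\circ(\CB H),
\]
indexed by the affine \'etale $U\to\CM$ and the $\CB H\in\Glo_{\fab}$. Both are finite flat over $A_U$. The map $\iota_H$ identifies $\bE_0[\widehat H]$ with the component $Y_1$ of $Y_H$, since both are open and closed and have the same fiber at $\xi$. So it gives a natural isomorphism of $\pi_*A_U$-algebras
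\[
\theta\colon\pi_*T\xrightarrow{\ \cong\ }\pi_*T'.
\]
We lift $\theta$ one prime at a time and then glue along an arithmetic square, following the pattern of the construction of $\CO^{\mathrm{top}}$ in \cite{Beh14}.

We need two results of Lurie about a $p$-complete ring $B$. The first is the Serre--Tate theorem \cite[Theorem 7.0.1 and \S7.4]{Ell1}. It says that a strict elliptic curve over $B$ is the same as an elliptic curve over $\pi_0B$ together with a lift of its $p$-divisible group to $B$. The second is that preorientations of such a curve are the same as preorientations of its $p$-divisible group, with the same Bott map, as both depend only on the formal group \cite[\S7.4]{Ell2}, \cite[\S2.2]{Ell3}.

\begin{lemma}\label{lem:padic}
For each prime $p$ there is a map of diagrams of rings $\Psi_p\colon T\to(T')^\wedge_p$ which induces $\theta$ on homotopy groups, followed by completion.
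\end{lemma}

\begin{proof}
Because of $\theta$, the functor $T'(U,-)$ is a preoriented $\rP$-divisible group $\bG$ over $A_U$ whose underlying classical object is $\bE_0[\rP^\infty]$. Put $B_U=(A_U)^\wedge_p$. The results just quoted give a preoriented elliptic curve $\bE'$ over $B_U$, naturally in $U$, which lifts $\bE_0$ and has the same preoriented $p$-divisible group as $\bG$. For $\ell\neq p$ the $\ell$-divisible groups are \'etale. They lift uniquely from $\pi_0B_U$ and have a unique preorientation. So $\bE'[\rP^\infty]\simeq\bG_{B_U}$ as preoriented $\rP$-divisible groups.

The Bott maps of $\bE$ and $\bE'$ are maps $\beta,\beta'\colon\omega_{\bE_0}\to\pi_2B_U$, and $\beta$ is invertible. Their ratio is an element of $\lim_U\pi_0B_U$. This ring injects into $\pi_0E_{s_p}$, because $\CM$ is flat over $\Z$ and $\CM_{\F_p}$ is integral. Over $E_{s_p}$, the restrictions of both $T$ and $T'$ to $p$-groups are identified with $\CB H\mapsto E_{s_p}^{\CB H}$. For $T$ this is the orientation, and for $T'$ it is \eqref{eq:untwisted}. By Proposition~\ref{prop:iota} the resulting equivalence of preoriented $p$-divisible groups induces $\theta$. So the ratio is $1$ over $E_{s_p}$, and hence $\beta'=\beta$.

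In particular $\bE'$ is oriented, so it is classified by a map $\Spec B_U\to(\CM,\CO^{\mathrm{top}})$. The underlying classical map factors through $U$, which is \'etale over $\CM$. We obtain ring maps $\psi_p\colon A_U\to B_U$, natural in $U$, with $\psi_p^*\bE\simeq\bE'$. They induce the completion map on $\pi_0$ by construction, and on all of $\pi_*$ because $\beta'=\beta$. We define $\Psi_p$ as the composite
\[
T(U,H)\to B_U\otimes_{\psi_p,A_U}T(U,H)\simeq B_U\otimes_{A_U}T'(U,H)\simeq T'(U,H)^\wedge_p,
\]
where the middle equivalence comes from $\psi_p^*\bE[\rP^\infty]\simeq\bG_{B_U}$.
\end{proof}

\begin{lemma}\label{lem:glue}
There is an equivalence of diagrams of rings $T\simeq T'$ which induces $\theta$.
\end{lemma}

\begin{proof}
Put $S=\prod_p(T')^\wedge_p$, so that $T'\simeq T'_\Q\times_{S_\Q}S$. The previous lemma gives a map $\widehat\Psi\colon T\to S$.

Let $P=\TMF_\Q$, so that $\pi_*P=\Q[c_4,c_6,\Delta^{-1}]$. The spectrum of this graded ring is the $\mathbb G_m$-torsor of $\omega$ over $\CM_\Q$. Hence each $\pi_*T(U,H)_\Q$ is an \'etale graded $\pi_*P$-algebra. By \'etale rigidity for graded homotopy rings \cite{HP23}, the space of $P$-algebra maps out of $T(U,H)_\Q$ is the discrete set of $\pi_*P$-algebra maps on homotopy groups. The same then holds for maps of diagrams. In particular $\theta$ lifts to a map of diagrams of $P$-algebras $\Psi_0\colon T_\Q\to T'_\Q$.

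We compare the two resulting maps $T_\Q\to S_\Q$. On the constant diagram $P$ they are given by two ring maps
\[
P\to\Bigl(\prod_p\TMF^\wedge_p\Bigr)_\Q,
\]
namely the canonical map and the one induced by the $\psi_p$. The kernel of $\pi_*\TMF^\wedge_p\to\lim_U\pi_*B_U$ is zero for $p\geq5$ and is torsion for $p=2,3$. So the two maps agree on homotopy groups. As $P$ is a localization of the free rational ring on $c_4$ and $c_6$, they are homotopic.

A choice of homotopy makes $\widehat\Psi_\Q$ a map of diagrams of $P$-algebras. It induces the same map on homotopy groups as $\Psi_0$, so the two are homotopic as maps to $S_\Q$. This defines a map $T\to T'$. It induces $\theta$ because $\pi_*T'$ is torsion-free, and so it is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:untwisted}]
Taking the limit over $U$ in Lemma~\ref{lem:glue} gives an equivalence on $\Glo_{\fab}$. It remains to show that $R^\circ$ is right Kan extended from $\Glo_{\fab}$, and we may do this over each $A_U$.

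The idempotent $\epsilon_1$ restricts to $\epsilon_1$ on subgroups. If $K$ is nonabelian, the geometric points of $Y_1\subset Y_K$ in characteristic zero are homomorphisms $\Lambda\to K$. These factor through proper subgroups, so $e_K$ vanishes on them by Lemma~\ref{lem:idem}. Thus $e_K\epsilon_1=0$ rationally, and Lemma~\ref{lem:abelian} applies.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We now combine the results of this part.

\begin{proof}[Proof of Theorem~\ref{intro:unique}]
If $R$ is connected, then $\Gamma$ is trivial by Proposition~\ref{prop:sectors}. So $R(-)=R^\circ$, which is equivalent to $\TMF_{\gl}(-)$ by Theorem~\ref{thm:untwisted}. Proposition~\ref{prop:genuine} gives an equivalence of global rings.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:classify}]
The existence of $\Gamma$ is Proposition~\ref{prop:sectors}, and $\Gamma$ is determined by the functor $\Rep(\Gamma,-)$. Part (2) is Theorem~\ref{thm:untwisted}. The rings $R^\circ(\CB G)$ have no nontrivial idempotents, so (2) shows that $\TMF_{\gl}$ is connected. Hence the group attached to the refinement $\TMF_{\gl}^\Gamma$ of Construction~\ref{con:twisted} is $\Gamma$. This completes (1).

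For (3), all tensor products are over $\TMF$. Write $\Gamma$ as the limit of a tower of finite quotients $\rho_i\colon\Gamma\to G_i$, and put
\[
C_i=\epsilon_{\rho_i}R(\CB G_i),\qquad C=\colim_iC_i.
\]
Then $E_s\otimes C_i\simeq E_s^{\mathcal P_i}$, where $\mathcal P_i\subset\CL_{\Gamma_s}\CB G_i$ consists of the homomorphisms whose restriction to $\Gamma$ is conjugate to $\rho_i$. This groupoid is nonempty by Lemma~\ref{lem:product}. Its objects are surjections, so their automorphism groups are abelian. By Lemma~\ref{lem:local}, $A_U\otimes C_i$ is finite flat of positive rank over $A_U$. So $A_U\otimes C$ is faithfully flat over $A_U$.

The evaluation maps $\CB G_i\times\CL_{G_i}X\to X$ and the K\"unneth formula give natural maps
\[
R(X)\to R(\CB G_i)\otimes R(\CL_{G_i}X)\to C_i\otimes R^\circ(\CL_{G_i}X)\to C\otimes R^\circ(\CL_{G_i}X).
\]
They are compatible as $i$ varies, since the two evaluation maps $\CB G_{i+1}\times\CL_{G_i}X\to X$ agree. As $\Gamma$ is small, $\CL_{G_i}X\simeq\CL_\Gamma X$ for $i$ large. In the limit we obtain a natural map of $C$-algebras $C\otimes R(X)\to C\otimes R^\circ(\CL_\Gamma X)$.

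Fix $X$ and such a large $i$. Our map is a base change of the map of perfect $\TMF$-modules $C_i\otimes R(X)\to C_i\otimes R^\circ(\CL_{G_i}X)$. By Lemma~\ref{lem:local}(2) with $c=0$, it suffices to show that this becomes an equivalence over each $E_s$. By \eqref{eq:untwisted} it then becomes the Borel cohomology of a map of groupoids
\[
\mathcal P_i\times\CL_{(\Gamma_s/\Gamma)\times G_i}X\to\mathcal P_i\times\CL_{\Gamma_s}X
\]
over $\mathcal P_i$. On the fiber over $\sigma$ this is restriction along $(\mathrm{pr},\sigma)\colon\Gamma_s\to(\Gamma_s/\Gamma)\times G_i$. That homomorphism is surjective with kernel $\ker\rho_i$. By the choice of $i$, every map $\CB\Gamma_s\to X$ is trivial on $\ker\rho_i$. So the restriction is an equivalence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:nogo}]
By base change it suffices to rule out a K\"unneth refinement of $\mathrm{Tmf}$. The sheaf $\CO^{\mathrm{top}}$ on the compactification $\overline\CM$ has regular rings as its affine sections. So by Proposition~\ref{prop:flat}, a refinement would give a finite \'etale cover $Y_{C_2}$ of $\overline\CM_\Q$. By Proposition~\ref{prop:iota}, its restriction to $\CM_\Q$ would contain $\bE_0[2]$ as a union of components. But $\bE_0[2]$ is ramified at the cusp, since $q^{1/2}$ is a $2$-torsion point of the Tate curve.
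\end{proof}

\end{document}
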